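\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs,enumerate,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\A}{\mathscr A}
\newcommand{\En}{\mathscr E}
\newcommand{\Hs}{\mathscr H}
\newcommand{\circr}{\mathbin{\text{\textcircled r}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\rank}{rank}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Expanders for nonpositively curved polyhedra]{Expanders with respect to nonpositively curved polyhedra and the rank metric}
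\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A sequence of $3$-regular graphs is constructed whose nonlinear spectral gap with respect to $CAT(0)$ polyhedral complexes is bounded below by a universal constant, independently of the dimension and of the shapes of the cells. The same graphs are expanders with respect to all Euclidean buildings, and with respect to the rank metric on matrices of any size over any field. The construction combines nonlinear spectral calculus with a superadditivity inequality for commuting families of isometric involutions.
\end{abstract}

\maketitle

\section{Introduction}

Let $G=(V,E)$ be a finite $d$-regular graph. Loops and multiple edges are allowed, and $E$ is a symmetric multiset of $d|V|$ ordered pairs. Given a metric space $(X,d_X)$, let $\gamma(G,d_X^2)$ be the least $\gamma\in[0,\infty]$ such that every $f:V\to X$ satisfies
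\begin{equation}\label{eq:poincare}
\frac1{|V|^2}\sum_{u,v\in V}d_X(f(u),f(v))^2\le\frac{\gamma}{|E|}\sum_{(u,v)\in E}d_X(f(u),f(v))^2 .
\end{equation}
When $X=\R$ this is the reciprocal of the spectral gap of $G$. Regular graphs $\{G_n\}_{n=1}^\infty$ of bounded degree and with $|V(G_n)|\to\infty$ are \emph{expanders with respect to $X$} if $\sup_n\gamma(G_n,d_X^2)<\infty$.

Mendel and Naor~\cite{MN14} built expanders with respect to all uniformly convex normed spaces by an iteration that alternates graph products with Ces\`aro averages. The iteration is driven by a \emph{nonlinear spectral calculus}, which says that averaging decreases $\gamma$ at a definite rate. Here we use this method for targets of nonpositive curvature.

\subsection{Expanders with respect to Hadamard spaces}
A Hadamard space is a complete $CAT(0)$ space~\cite{BH}. It is an open question whether some sequence of graphs is an expander with respect to every Hadamard space; see~\cite{MN15,EMN19} and the recent account in~\cite{EMN25}. Since $\ell_2$-sums of Hadamard spaces are Hadamard, the question asks for a bound on $\gamma$ that is uniform in the target.

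For several targets every classical expander works. This is so for Hadamard manifolds~\cite{Wan}, for spaces whose Izeki--Nayatani invariant is less than $1$~\cite{IN}, and hence for $CAT(0)$ cube complexes~\cite{FT}. Euclidean buildings were treated in~\cite{NS,IKN}, with constants that depend on the rank. On the other hand, Gromov~\cite{Gro} and Kondo~\cite{Kon} showed that expanders of logarithmic girth embed with bounded distortion into two-dimensional piecewise Euclidean $CAT(0)$ cones. Mendel and Naor~\cite{MN15} constructed expanders with respect to a Hadamard space made of such cones over random graphs. Eskenazis, Mendel and Naor~\cite{EMN19} found metric spaces that embed coarsely into no Hadamard space, but the graphs underlying their examples have unbounded degree.

We answer the question for polyhedral targets.

\begin{theorem}[Expanders for nonpositively curved polyhedra]\label{thm:main}
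There exist $C\in(0,\infty)$ and $3$-regular graphs $\{G_n\}_{n=1}^\infty$ with $|V(G_n)|\to\infty$ such that
$$\sup_{n\in\N}\gamma(G_n,d_X^2)\le C$$
whenever $X$ is a Hadamard space of one of the following types.
\begin{enumerate}[(I)]
\item A Euclidean polyhedral complex which is locally finite or has finitely many isometry types of cells.
\item The Euclidean cone over a spherical polyhedral complex with finitely many isometry types of cells.
\item A space all of whose tangent cones are of type (II).
\end{enumerate}
\end{theorem}

Type (III) includes all complete Euclidean buildings, discrete or not, since their spaces of directions are spherical buildings~\cite{KL}. Because $C$ is universal, the conclusion passes to $\ell_2$-sums and ultralimits of these spaces. By Gromov's argument (see~\cite[Sec.~1.1]{MN14}), there are no coarse embeddings $G_n\to X_n$ with common moduli, even when the polyhedron $X_n$ and its dimension are chosen after $G_n$.

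We do not settle the question for arbitrary Hadamard spaces. The polyhedral structure is needed only for Proposition~\ref{prop:key} below, where it enters through the following property.

\begin{definition}[Flat stratification]\label{def:strat}
A subset $F$ of a Hadamard space $Z$ is a \emph{stratum} if there are an open set $U\supseteq F$, an open convex set $B\subseteq\R^k$ with $k\ge0$, a pointed metric space $(N,n_0)$, and an isometry of $U$ onto the $\ell_2$-product $B\times N$ that maps $F$ onto $B\times\{n_0\}$. We call $Z$ \emph{flatly stratified} if it is separable and is a countable union of strata.
\end{definition}

This class is closed under rescaling and finite $\ell_2$-products. Write
$$\gamma_*(G)=\max\Big\{1,\ \sup_Z\gamma(G,d_Z^2)\Big\},$$
where $Z$ ranges over all flatly stratified Hadamard spaces. Theorem~\ref{thm:main} is deduced in Section~\ref{sec:deduce} from the following statement.

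\begin{theorem}\label{thm:strat}
There are $3$-regular graphs $\{G_n\}_{n=1}^\infty$ with $|V(G_n)|\to\infty$ and $\sup_n\gamma_*(G_n)<\infty$.
\end{theorem}

\subsection{The rank metric}
The independence of the dimension has a consequence in linear algebra.

\begin{corollary}[Expanders for the rank metric]\label{cor:rank}
Let $C$ and $G_n=(V_n,E_n)$ be as in Theorem~\ref{thm:main}. For every field $\F$, all $n,k,l\in\N$ and all matrices $\{M_v\}_{v\in V_n}\subseteq\F^{k\times l}$,
$$\frac1{|V_n|^2}\sum_{u,v\in V_n}\rank(M_u-M_v)\le\frac{C}{|E_n|}\sum_{(u,v)\in E_n}\rank(M_u-M_v).$$
The same inequality holds for subspaces $\{W_v\}_{v\in V_n}$ of a common finite dimension in an $\F$-vector space, with $\dim(W_u/(W_u\cap W_v))$ in place of $\rank(M_u-M_v)$.
\end{corollary}

Over $\mathbb C$ such an inequality follows from the case of Hadamard manifolds, since the relevant building lies at infinity of a symmetric space. In positive characteristic there are classical expanders for which it fails; see Remark~\ref{rem:SL3}.

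\subsection{The strategy of the construction}

\subsubsection{A weak requirement on the base graph}
The iteration of~\cite{MN14}, which follows Reingold, Vadhan and Wigderson~\cite{RVW}, needs a spectral calculus and a base graph. The calculus is known for all Hadamard spaces~\cite{MN13}, so the problem is to find a base graph. The calculus has the optimal rate, and as a result the following modest estimate is enough.

\begin{lemma}[Existence of base graphs]\label{lem:base}
There are $17$-regular graphs $\{B_\ell\}_{\ell=2}^\infty$ such that $|V(B_\ell)|\to\infty$ and
$$\lim_{\ell\to\infty}\frac{\gamma_*(B_\ell)}{\log|V(B_\ell)|}=0 .$$
\end{lemma}

Enflo's inequality~\cite{Enf} shows that this ratio is bounded for suitable lamplighter groups. What is needed is therefore a gain of an arbitrarily large constant factor.

\subsubsection{Commuting families of involutions}
By an involution of $Z$ we mean an isometry $s$ with $s^2=\mathrm{id}$. For an involution $s$, a family of involutions $\alpha=(\alpha_1,\dots,\alpha_m)$ and $q\in Z$, set
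$$\f_s(q)=\frac14d(q,sq)^2\qquad\text{and}\qquad\En_\alpha(q)=\frac1m\sum_{j=1}^m\f_{\alpha_j}(q).$$

\begin{proposition}[Superadditivity of displacement]\label{prop:key}
For all $m\in\N$, $A\ge1$ and $\eta\in(0,1)$ there is $L=L(m,A,\eta)<\infty$ with the following property. Let $\alpha=(\alpha_j)_{j=1}^m$ and $\beta=(\beta_j)_{j=1}^m$ be involutions of a flatly stratified Hadamard space $Z$, with $\alpha_i\beta_j=\beta_j\alpha_i$ for all $i,j$. Put $\delta=(\alpha_j\beta_j)_{j=1}^m$. If $z\in Z$ satisfies $\En_\alpha(z)+\En_\beta(z)\le A$, then there is $p\in Z$ with $d(p,z)\le L$ and
$$\En_\alpha(p)+\En_\beta(p)\le\frac32\En_\delta(z)+\eta .$$
\end{proposition}

This is in the spirit of Monod's splitting theorem for product groups~\cite{Mon}, but it assumes nothing about minimal invariant sets, and $L$ does not depend on $Z$. We prove it by spreading the two families around the two circles of a torus and minimizing a Dirichlet energy with potentials. Almost everywhere the minimizer has a Hessian in the Euclidean sense, which allows a Bochner-type argument. The use of Euclidean Bochner formulas for singular targets goes back to Gromov and Schoen~\cite{GS}; we do not need their regularity theory.

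The point of Proposition~\ref{prop:key} is that $3/2<2$. If $\alpha$, $\beta$ and $\delta$ are conjugate, repeated application makes $\En_\alpha$ arbitrarily small at a controlled distance from the starting point. For a finite group $\Gamma$, the left actions on the first, the second and both coordinates of $\Gamma\times\Gamma$ are indeed conjugate. This is the mechanism behind the mitotic groups of Baumslag, Dyer and Heller~\cite{BDH}. Applied to lamplighter groups, it yields Lemma~\ref{lem:base}.

\section{Preliminary results on Hadamard spaces}\label{sec:prelim}

We refer to~\cite{BH,Stu} for the standard facts in this section. Throughout, $(Z,d)$ is a Hadamard space.

\subsection{Midpoints and barycenters}
If $c$ is the midpoint of $p$ and $q$, then for every $z$,
\begin{equation}\label{eq:CN}
d(z,c)^2\le\tfrac12d(z,p)^2+\tfrac12d(z,q)^2-\tfrac14d(p,q)^2 .
\end{equation}
The metric is jointly convex, and any four points satisfy
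\begin{equation}\label{eq:quad}
d(p_1,p_3)^2+d(p_2,p_4)^2\le d(p_1,p_2)^2+d(p_2,p_3)^2+d(p_3,p_4)^2+d(p_4,p_1)^2 .
\end{equation}
A probability measure $\mu$ with separable support and finite second moment has a barycenter $b$, and for every $z$,
\begin{equation}\label{eq:var}
d(z,b)^2+\int d(b,q)^2\,d\mu(q)\le\int d(z,q)^2\,d\mu(q).
\end{equation}
Barycenters satisfy Jensen's inequality and are $1$-Lipschitz for the Wasserstein distance $W_1$.

\subsection{Tangent cones}
Let $T_qZ$ be the completed tangent cone at $q$. We write $|a|$ for the distance from $a$ to the apex, $|a-b|$ for the distance between $a$ and $b$, and $2\ip ab=|a|^2+|b|^2-|a-b|^2$. The function $\ip\cdot b$ is $|b|$-Lipschitz. The map $\log_q:Z\to T_qZ$ is $1$-Lipschitz, and $|\log_qz|=d(q,z)$. If $(q_t)_{t\in[0,1]}$ is the geodesic from $q$ to $z$, then the right derivative of $d(q_t,z')^2$ at $0$ is $-2\ip{\log_qz}{\log_qz'}$.

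Let $a+b$ denote twice the midpoint of $a$ and $b$. Since $a,b$ lie in a flat sector, possibly degenerate,
\begin{equation}\label{eq:sum}
|a+b|^2=|a|^2+|b|^2+2\ip ab=\ip a{a+b}+\ip b{a+b}\ge4\ip ab .
\end{equation}
Applying~\eqref{eq:CN} in $T_qZ$ gives
\begin{equation}\label{eq:super}
\ip ac+\ip bc\le\ip{a+b}c .
\end{equation}
This addition is not associative in general. However, if $q$ lies in a stratum of dimension $k$, then $T_qZ$ has $\R^k$ as a Euclidean factor, and sums are computed in each factor separately. So for $h,h'\in\R^k$,
\begin{equation}\label{eq:factor}
\ip{h+a}c=\ip hc+\ip ac\qquad\text{and}\qquad(h+a)+(h'+b)=(h+h')+(a+b).
\end{equation}

\subsection{Involutions}
For an involution $s$ let $P_sq$ be the midpoint of $q$ and $sq$. Then $P_s$ is the nearest point projection onto the fixed set of $s$, and $\f_s(q)=d(q,P_sq)^2$. Thus $P_s$ and $\sqrt{\f_s}$ are $1$-Lipschitz and $\f_s$ is convex. Along the geodesic $(q_t)$ from $q$ to $z$,
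\begin{equation}\label{eq:phi}
\frac{d}{dt}\Big|_{t=0^+}\f_s(q_t)=-2\ip{\log_qP_sq}{\log_qz}\le\f_s(z)-\f_s(q).
\end{equation}
Indeed, the inequality follows from convexity, and the equality from
$$\f_s(q)-2t\ip{\log_qP_sq_t}{\log_qz}\le|t\log_qz-\log_qP_sq_t|^2\le\f_s(q_t)\le d(q_t,P_sq)^2 .$$

\begin{lemma}\label{lem:rect}
Let $s,s'$ be commuting involutions, and put $v=\log_qP_sq$, $w=\log_qP_{s'}q$ and $\xi=\log_qP_{ss'}q$. Then
$$|\xi|^2\ge|v|^2+|w|^2-2\ip vw\qquad\text{and}\qquad|\xi-(v+w)|^2\le4\ip vw .$$
In particular $\ip vw\ge0$.
\end{lemma}

\begin{proof}
The vectors $2v,2w,2\xi$ are the logarithms of $sq,s'q,ss'q$. We have $d(sq,s'q)=2|\xi|$, $d(ss'q,sq)=2|w|$ and $d(ss'q,s'q)=2|v|$. Hence $|v-w|\le|\xi|$, which is the first assertion. Likewise $|\xi-v|\le|w|$ and $|\xi-w|\le|v|$. Squaring and adding these gives $\ip\xi v+\ip\xi w\ge|\xi|^2$. By~\eqref{eq:sum} and~\eqref{eq:super},
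\[
|\xi-(v+w)|^2\le|v+w|^2-|\xi|^2\le|v+w|^2-|v-w|^2=4\ip vw.\qedhere
\]
\end{proof}

\section{The iterative construction}\label{sec:iter}

In this section Theorem~\ref{thm:strat} is derived from Lemma~\ref{lem:base}. If $G$ is $d$-regular with normalized adjacency matrix $A_G$, let $\A_t(G)$ be the $td^{t-1}$-regular graph with normalized adjacency matrix $\frac1t\sum_{s=0}^{t-1}A_G^s$. Hadamard spaces have metric Markov cotype $2$ with a universal constant~\cite{MN13}, so~\cite[Lem.~3.1]{MN14} gives the following result.

\begin{theorem}[Mendel and Naor]\label{thm:calculus}
There is a universal $C_0\ge1$ such that for every Hadamard space $X$, every regular graph $G$ and every $t\in\N$,
$$\gamma(\A_t(G),d_X^2)\le C_0\max\Big\{1,\frac{\gamma(G,d_X^2)}t\Big\}.$$
\end{theorem}

If $G$ is $d$-regular and $D\ge d$, let $\mathscr C_D(G)$ be the $D$-regular graph obtained by taking $\lfloor D/d\rfloor$ copies of each edge and adding loops. The copies make up at least half of the edges, so $\gamma_*(\mathscr C_D(G))\le2\gamma_*(G)$.

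Let $G=(V,E)$ be $D$-regular and let $B$ be a $d$-regular graph on $[D]=\{1,\dots,D\}$. Number the edges leaving each vertex of $G$, and pair each edge with a reversed copy of it. This defines an involution $\iota$ of $V\times[D]$. In the \emph{replacement product} $G\circr B$, the vertex $(v,i)$ is joined to $\iota(v,i)$, and to $(v,j)$ for each edge $(i,j)$ of $B$. This graph is $(d+1)$-regular. The estimate for this product in~\cite{MN14} is quadratic in the Poincar\'e constant of $B$, and we need a linear one.

\begin{lemma}\label{lem:replace}
$\gamma_*(G\circr B)\le17(d+1)\gamma_*(G)\gamma_*(B)$.
\end{lemma}

\begin{proof}
Fix a flatly stratified $Z$ and $f:V\times[D]\to Z$. Let $a^2$ and $b^2$ be the mean squared lengths under $f$ of the edges coming from $B$ and from $\iota$, respectively. Let $g(v)$ be the barycenter of $f(v,\cdot)$, and let $c^2$ be the mean of $d_Z(f(v,i),g(v))^2$. By~\eqref{eq:var}, $c^2\le\gamma_*(B)a^2$. The root mean square length under $g$ of the edges of $G$ is at most $2c+b$. So the root mean square distance between two independent values of $f$ is at most
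$$2c+\sqrt{\gamma_*(G)}\,(2c+b)\le\sqrt{\gamma_*(G)\gamma_*(B)}\,(4a+b).$$
Finally $(4a+b)^2\le17(da^2+b^2)$, and the mean squared edge length in $G\circr B$ is $(da^2+b^2)/(d+1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:strat}]
Put $D=|V(B_\ell)|$ and let $t$ be the largest integer with $t18^{t-1}\le D$. Then $t$ is comparable to $\log D$. By Lemma~\ref{lem:base} we may fix $\ell$ such that $612C_0\gamma_*(B_\ell)\le t$. Let $G_0'$ be one vertex with $18$ loops, and define
$$G_{n+1}'=\mathscr C_D(\A_t(G_n'))\circr B_\ell .$$
The graph $G_n'$ is $18$-regular and has $D^n$ vertices. We have $\gamma_*(G_0')=1\le t$. If $\gamma_*(G_n')\le t$, then Theorem~\ref{thm:calculus} and Lemma~\ref{lem:replace} give
$$\gamma_*(G_{n+1}')\le17\cdot18\cdot2C_0\cdot\gamma_*(B_\ell)\le t .$$
Let $G_n$ be the replacement product of $G_n'$ with the $18$-cycle. This cycle has $\gamma_*\le81$ by the triangle inequality. So $G_n$ is $3$-regular and $\gamma_*(G_n)\le51\cdot81t$.
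\end{proof}

\section{Superadditivity for commuting involutions}\label{sec:key}

This section contains the proof of Proposition~\ref{prop:key}, whose notation we keep.

\subsection{A variational problem on the torus}
Let $\T=\R/\Z$. For $t\in[\frac{j-1}m,\frac jm)$ write $\alpha(t)=\alpha_j$ and $\beta(t)=\beta_j$. Let $\Hs=L_2(\T^2,Z)$ and denote its metric by $\rho$. This is a Hadamard space in which geodesics are computed pointwise. We identify points of $Z$ with constant maps. Integrals are over $\T^2$ unless a domain is indicated.

For $p\in\Hs$ and $h\in\R^2$ write $p^h=p(\cdot+h)$. Put $e_1=(1,0)$, $e_2=(0,1)$ and $e_3=(1,1)$, and define
$$Q_i(p,t)=\rho(p,p^{te_i})^2,\qquad D_i(p)=\sup_{t>0}\frac{Q_i(p,t)}{t^2}=\lim_{t\to0}\frac{Q_i(p,t)}{t^2}.$$
The supremum is a limit because $\sqrt{Q_i(p,\cdot)}$ is continuous and subadditive. These are the directional energies of Korevaar and Schoen~\cite{KS}. They are convex and lower semicontinuous. If $D_i(p)<\infty$, then on almost every line in direction $e_i$ the map $p$ agrees almost everywhere with an absolutely continuous curve, and $D_i(p)=\int|\partial_ip|^2$, where $|\partial_ip|$ is the speed of this curve. If a measurable set $S$ is invariant under $\R e_i$, we define $Q_i^S$ and $D_i^S$ by integrating over $S$ only.

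For $\lambda\ge1$ let $y\in\Hs$ minimize
$$\mathscr F_\lambda(p)=D_1(p)+D_2(p)+\int\Big(\f_{\alpha(x_1)}(p(x))+\f_{\beta(x_2)}(p(x))+\frac{d(p(x),z)^2}\lambda\Big)dx .$$
The minimizer exists because $\mathscr F_\lambda$ is lower semicontinuous and strongly convex, and $\mathscr F_\lambda(y)\le\mathscr F_\lambda(z)\le A$. By the triangle inequality $D_3(y)<\infty$. Put $R=\rho(y,z)$, and consider the following vectors in $T_{y(x)}Z$:
$$v=\log_yP_{\alpha(x_1)}y,\qquad w=\log_yP_{\beta(x_2)}y,\qquad\xi=\log_yP_{\alpha(x_1)\beta(x_2)}y,\qquad\omega=\log_yz .$$
Their norms belong to $L_2(\T^2)$. Inner products of such vectors are measurable in $x$, since angles are upper semicontinuous.

\subsection{Second derivatives of the minimizer}
Let $M_i^tp$ be the midpoint of $p^{te_i}$ and $p^{-te_i}$. The implicit constant in the next lemma will not enter the final estimate.

\begin{lemma}\label{lem:second}
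For $i\in\{1,2,3\}$ we have $\rho(y,M_i^ty)=O(t^2)$ as $t\to0^+$.
\end{lemma}

\begin{proof}
The integral term of $\mathscr F_\lambda$ is Lipschitz on bounded subsets of $\Hs$. So there is $K<\infty$ such that
\begin{equation}\label{eq:almostmin}
\rho(p,y)\le1\implies D_1(y)+D_2(y)\le D_1(p)+D_2(p)+K\rho(p,y).
\end{equation}
Let $S_i^tp$ be the barycenter in $\Hs$ of $p^{se_i}$, where $s$ is uniform on $[-t,t]$. The maps $S_i^t$ and $M_i^t$ are $1$-Lipschitz and commute with translations, so they increase none of the energies $D_j$. A shift of $[-t,t]$ by $\e\in(0,2t)$ can be realized by moving mass $\e/(2t)$ through the distance $2t$. The $W_1$ bound for barycenters therefore gives
\begin{equation}\label{eq:window}
D_i(S_i^tp)\le\frac{Q_i(p,2t)}{4t^2}.
\end{equation}

Fix $i\in\{1,2\}$ and put
$$\Theta(t)=\sup_{0<s\le t}\Big(D_i(y)-\frac{Q_i(y,2s)}{4s^2}\Big)\in[0,D_i(y)].$$
For $0<s\le t$ we have $Q_i(y,s)-\frac14Q_i(y,2s)\le t^2\Theta(t)$. The mean of the squared distances from any point of $\Hs$ to $y^{se_i}$ and $y^{-se_i}$ is at least $\frac14Q_i(y,2s)$. Hence, by~\eqref{eq:var} and~\eqref{eq:CN},
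$$\max\{\rho(y,S_i^ty),\rho(y,M_i^ty)\}\le t\sqrt{\Theta(t)} .$$
For small $t$, apply~\eqref{eq:almostmin} to $S_i^sy$ with $s\le t$ and use~\eqref{eq:window}. This gives $\Theta(t)\le Kt\sqrt{\Theta(t)}$. Consequently
\begin{equation}\label{eq:Kt2}
\max\{\rho(y,S_i^ty),\rho(y,M_i^ty)\}\le Kt^2\qquad(i=1,2).
\end{equation}

For the diagonal direction put $q=M_1^ty$. By convexity of the metric, $M_3^ty$ is within distance $\frac12\sqrt{Q_2(y,2t)}$ of both $q^{te_2}$ and $q^{-te_2}$. We now use~\eqref{eq:CN}, \eqref{eq:window} and~\eqref{eq:almostmin} in turn, noting that $D_1(S_2^tq)\le D_1(y)$:
$$\rho(M_3^ty,M_2^tq)^2\le\frac{Q_2(y,2t)-Q_2(q,2t)}4\le t^2\big(D_2(y)-D_2(S_2^tq)\big)\le Kt^2\rho(y,S_2^tq).$$
By~\eqref{eq:Kt2}, both $\rho(y,S_2^tq)$ and $\rho(y,M_2^tq)$ are at most $2Kt^2$. Hence $\rho(y,M_3^ty)\le4Kt^2$.
\end{proof}

We shall use the following elementary fact.

\begin{lemma}\label{lem:conv}
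Let $\mu$ be a finite signed measure on $\T^2$, and let $k_t$ be probability measures supported within distance $O(t)$ of $0$. Suppose that every $k_t*\mu$ has a density. Then as $t\to0$ these densities converge in measure to the density of the absolutely continuous part of $\mu$.
\end{lemma}

\begin{proof}
For the absolutely continuous part the convergence holds in $L_1$, so assume that $\mu$ is singular. Given $\e>0$, choose a compact null set whose complement has $|\mu|$-measure less than $\e$. Outside an $O(t)$-neighborhood of this set, the density of $k_t*\mu$ has $L_1$ norm at most $\e$. The area of the neighborhood tends to $0$.
\end{proof}

For $z'\in Z$ let $u_{z'}(x)=d(z',y(x))^2$. By convexity and the triangle inequality,
$$u_{z'}(x+te_i)+u_{z'}(x-te_i)-2u_{z'}(x)\ge-4\,d(z',y(x))\,d\big(y(x),M_i^ty(x)\big).$$
By Lemma~\ref{lem:second} the right-hand side is $O(t^2)$ in $L_1$. The left-hand side has integral zero, so it too is $O(t^2)$ in $L_1$. Thus the distributions $\partial_1^2u_{z'}$, $\partial_2^2u_{z'}$ and $(\partial_1+\partial_2)^2u_{z'}$ are finite measures, and hence so is $\partial_1\partial_2u_{z'}$.

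Enumerate countably many strata that cover $Z$. For each such stratum $F$, let $\Omega_F$ be the set of $x$ for which $F$ is the first one containing $y(x)$. These sets partition $\T^2$. Identify $F$ with a convex subset of $\R^k$. It is convex in $Z$ by uniqueness of geodesics.

On $F$, each coordinate is a linear combination of a constant and of functions $d(z',\cdot)^2$ with $z'\in F$. The same combinations of the functions $u_{z'}$ define a map $g_F:\T^2\to\R^k$ that agrees with $y$ on $y^{-1}(F)$. Its first derivatives are in $L_1$ and its second derivatives are finite measures. For $x\in\Omega_F$ let
$$H_1(x),\ H_2(x),\ H_{12}(x)\in\R^k\subseteq T_{y(x)}Z$$
be the densities of the absolutely continuous parts of $\partial_1^2g_F$, $\partial_2^2g_F$ and $\partial_1\partial_2g_F$. Put
\begin{equation}\label{eq:H3}
H_3=H_1+H_2+2H_{12}.
\end{equation}

As $t\to0$, all $x\in\Omega_F$ outside a set of measure $o(1)$ satisfy $y(x\pm te_i)\in F$. For these $x$, the vector
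$$h_i^t(x)=\frac2{t^2}\log_{y(x)}M_i^ty(x)$$
is the second difference quotient of $g_F$ in direction $e_i$. That quotient is the convolution of $\partial_{e_i}^2g_F$ with a probability measure on $[-te_i,te_i]$. By Lemma~\ref{lem:conv}, $|h_i^t-H_i|\to0$ in measure. By Lemma~\ref{lem:second} the functions $|h_i^t|$ are bounded in $L_2$, so $|H_i|\in L_2$. Let $\zeta$ be one of the fields $H_j$, or $\log_yp$ with $p\in\Hs$. The functions $|h_i^t||\zeta|$ are uniformly integrable, and therefore
\begin{equation}\label{eq:weak}
\ip{h_i^t}\zeta\longrightarrow\ip{H_i}\zeta\quad\text{in }L_1(\T^2).
\end{equation}

\begin{lemma}\label{lem:subgrad}
Let $i\in\{1,2,3\}$ and let $S$ be measurable and invariant under $\R e_i$. Then every $p\in\Hs$ satisfies
$$D_i^S(p)\ge D_i^S(y)-2\int_S\ip{H_i}{\log_yp}.$$
\end{lemma}

\begin{proof}
We may assume that $D_i^S(p)<\infty$. Apply~\eqref{eq:quad} to $p(x)$, $p(x+te_i)$, $y(x+te_i)$, $y(x)$, integrate over $S$, and use~\eqref{eq:CN}. The result is
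\begin{align*}
\int_S\big(d(p,M_i^ty)^2-d(p,y)^2\big)&\le\frac{Q_i^S(p,t)+Q_i^S(y,t)}2-\frac{Q_i^S(y,2t)}4\\
&=\frac{t^2}2\big(D_i^S(p)-D_i^S(y)\big)+o(t^2).
\end{align*}
Since $\log_y$ is $1$-Lipschitz, the integrand on the left is at least $-t^2\ip{h_i^t}{\log_yp}$. The lemma now follows from~\eqref{eq:weak}.
\end{proof}

\subsection{The Euler--Lagrange and Bochner inequalities}
Put $a=H_1+v$ and $b=H_2+w$.

\begin{lemma}\label{lem:EL}
Almost everywhere, $|a+b|\le|\omega|/\lambda$.
\end{lemma}

\begin{proof}
Fix $z'\in Z$ and a smooth $\psi:\T^2\to[0,1]$. Write $u=u_{z'}$ and $\zeta=\log_yz'$. For $\theta\in(0,1)$ put $\kappa=1-\theta\psi$, and let $p(x)$ be the point at the fraction $\kappa(x)$ of the geodesic from $z'$ to $y(x)$. Comparison with a Euclidean triangle gives
$$d(p(x),p(x'))^2\le\kappa(x)\kappa(x')d(y(x),y(x'))^2+\big(\kappa(x)-\kappa(x')\big)\big(\kappa(x)u(x)-\kappa(x')u(x')\big).$$
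Hence $|\partial_ip|^2\le\kappa^2|\partial_iy|^2+\partial_i\kappa\,\partial_i(\kappa u)$ for $i=1,2$, and so
$$D_i(p)\le D_i(y)+\theta\int\big(u\,\partial_i^2\psi-2\psi|\partial_iy|^2\big)+O(\theta^2).$$
The integral term of $\mathscr F_\lambda(p)$ is differentiated at $\theta=0$ by~\eqref{eq:phi}, the first variation formula and dominated convergence. Since $y$ is the minimizer and $\psi$ is arbitrary, we obtain the inequality of measures
\begin{equation}\label{eq:subharm}
\tfrac12\big(\partial_1^2u+\partial_2^2u\big)\ge|\partial_1y|^2+|\partial_2y|^2+\ip v\zeta+\ip w\zeta+\tfrac1\lambda\ip\omega\zeta .
\end{equation}

Let $F$ be one of the strata and let $U\cong B\times N$ be its neighborhood from Definition~\ref{def:strat}. Suppose that $z'\in U$, and let $z'_B$ be its component in $B$. On $y^{-1}(F)$ the function $u-|g_F-z'_B|^2$ is constant. By the first variation formula, the $\R^k$-component of $\zeta$ there is $z'_B-g_F$. Also $|\partial_ig_F|=|\partial_iy|$ almost everywhere on $y^{-1}(F)$, as one sees at density points along lines. Expanding the second differences of $|g_F-z_B'|^2$ and applying Lemma~\ref{lem:conv}, we find that on $\Omega_F$ the absolutely continuous part of $\frac12\partial_i^2u$ has density $|\partial_iy|^2-\ip{H_i}\zeta$. So~\eqref{eq:subharm} and~\eqref{eq:factor} imply that almost everywhere on $\Omega_F$,
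\begin{equation}\label{eq:test}
\ip a\zeta+\ip b\zeta\le\frac{|\omega||\zeta|}\lambda .
\end{equation}
Let $z'$ run through a countable dense subset of $U$. The positive multiples of the resulting vectors $\zeta$ are dense in $T_{y(x)}Z$. So for almost every $x$, \eqref{eq:test} holds for all $\zeta\in T_{y(x)}Z$. Take $\zeta=a+b$ and use~\eqref{eq:sum}.
\end{proof}

\begin{lemma}\label{lem:bochner}
$\displaystyle\int\big(|H_{12}|^2+\ip vw\big)\le\frac{R^2}{4\lambda^2}$.
\end{lemma}

\begin{proof}
By~\eqref{eq:factor}, \eqref{eq:sum} and Lemma~\ref{lem:EL},
$$\int\big(\ip{H_1}{H_2}+\ip{H_1}w+\ip{H_2}v+\ip vw\big)=\int\ip ab\le\frac{R^2}{4\lambda^2}.$$
The projection $P_{\alpha(x_1)}$ is $1$-Lipschitz and does not depend on $x_2$. So $p=P_{\alpha(x_1)}y$ satisfies $D_2(p)\le D_2(y)$, and Lemma~\ref{lem:subgrad} gives $\int\ip{H_2}v\ge0$. By symmetry $\int\ip{H_1}w\ge0$. It remains to show that $\int\ip{H_1}{H_2}\ge\int|H_{12}|^2$.

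Take $p=M_1^ty$. Lemma~\ref{lem:subgrad} gives
$$\int\ip{H_2}{h_1^t}\ge\frac{D_2(y)-D_2(p)}{t^2}=\int\frac1{t^2}\Big(\frac{|\partial_2y^{te_1}|^2+|\partial_2y^{-te_1}|^2}2-|\partial_2p|^2\Big).$$
The last integrand is nonnegative by convexity of the metric. On the set where $y(x\pm te_1)\in F$, the point $p(x)$ is the Euclidean mean of $g_F(x\pm te_1)$. So almost everywhere on this set the integrand equals
$$\Big|\frac{\partial_2g_F(x+te_1)-\partial_2g_F(x-te_1)}{2t}\Big|^2 .$$
By Lemma~\ref{lem:conv}, the integrand therefore converges in measure to $|H_{12}|^2$ on each $\Omega_F$. Fatou's lemma and~\eqref{eq:weak} complete the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:key}}
By~\eqref{eq:factor} we have $a+b=(H_1+H_2)+(v+w)$. So~\eqref{eq:H3}, Lemma~\ref{lem:rect} and Lemma~\ref{lem:EL} give
\begin{equation}\label{eq:diagsmall}
|H_3+\xi|\le\frac{|\omega|}\lambda+2|H_{12}|+2\sqrt{\ip vw}.
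\end{equation}
By Lemma~\ref{lem:bochner}, the right-hand side has $L_2$ norm at most $3R/\lambda$. Thus $y$ is almost critical along diagonal circles as well.

Put $r=\eta/(6m^2A)$ and $S=\{(t,t+s):t\in\T,\ s\in[0,r]\}$. This set has area $r$ and is invariant under $\R e_3$. Lemma~\ref{lem:subgrad}, applied to the constant map $z$, and~\eqref{eq:phi} give
$$D_3^S(y)\le2\int_S\ip{H_3}\omega\qquad\text{and}\qquad|\xi|^2\le\f_{\alpha(x_1)\beta(x_2)}(z)+2\ip\xi\omega .$$
Integrate the second inequality over $S$ and add it to the first. By~\eqref{eq:factor} and~\eqref{eq:diagsmall}, the terms involving $\omega$ contribute at most $6R^2/\lambda$. By Lemma~\ref{lem:rect} and Lemma~\ref{lem:bochner}, replacing $|\xi|^2$ by $|v|^2+|w|^2$ costs at most $R^2/(2\lambda^2)$. Hence
$$D_3^S(y)+\int_S\big(|v|^2+|w|^2\big)\le\int_S\f_{\alpha(x_1)\beta(x_2)}(z)\,dx+\frac{7R^2}\lambda .$$
The coordinates $x_1,x_2$ lie in different arcs $[\frac{j-1}m,\frac jm)$ on at most a fraction $mr$ of $S$. Moreover $\f_{\alpha_i\beta_j}(z)\le2\f_{\alpha_i}(z)+2\f_{\beta_j}(z)\le2mA$ for all $i,j$. Consequently
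\begin{equation}\label{eq:strip}
\frac1r\Big(D_3^S(y)+\int_S\big(|v|^2+|w|^2\big)\Big)\le\En_\delta(z)+\frac\eta3+\frac{7R^2}{\lambda r}.
\end{equation}

For almost every $s\in[0,r]$ consider the closed curve $t\mapsto y(t,t+s)$. Let $K_s,V_s,W_s$ be the $L_2(dt)$ norms of $|\partial_3y|,|v|,|w|$ along it. The curve has length at most $K_s$, hence diameter at most $K_s/2$. The functions $\sqrt{\f_{\alpha_j}}$ and $\sqrt{\f_{\beta_j}}$ are $1$-Lipschitz, so every point $q$ of the curve satisfies
$$\En_\alpha(q)+\En_\beta(q)\le\Big(V_s+\frac{K_s}2\Big)^2+\Big(W_s+\frac{K_s}2\Big)^2\le\frac32\big(V_s^2+W_s^2+K_s^2\big).$$
Let $p\in Z$ be the barycenter of $y(x)$ for $x$ uniform on $S$. By Jensen's inequality and~\eqref{eq:strip},
\begin{equation}\label{eq:final}
\En_\alpha(p)+\En_\beta(p)\le\frac32\En_\delta(z)+\frac\eta2+\frac{21R^2}{2\lambda r}\qquad\text{and}\qquad d(p,z)^2\le\frac{R^2}r\le\frac{\lambda A}r .
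\end{equation}

It remains to choose $\lambda$. Let $I(\lambda)=\min\mathscr F_\lambda\in[0,A]$. Testing $\mathscr F_{2\lambda}$ on $y$ gives $I(2\lambda)\le I(\lambda)-R^2/(2\lambda)$. Put $n=\lceil42A/(\eta r)\rceil$. By telescoping, some $\lambda\in\{1,2,\dots,2^{n-1}\}$ satisfies $R^2/\lambda\le2A/n\le\eta r/21$. For this $\lambda$, \eqref{eq:final} proves the proposition with $L=\sqrt{2^nA/r}$.\qed

\section{The base graphs}\label{sec:base}

\subsection{Almost fixed points}
We first apply Proposition~\ref{prop:key} to conjugate families.

\begin{lemma}\label{lem:afp}
For every $m\in\N$ and $\e>0$ there is $R(m,\e)<\infty$ with the following property. Let $Z,\alpha,\beta$ be as in Proposition~\ref{prop:key}, and let $\sigma,\tau$ be isometries of $Z$ such that
$$\sigma\beta_j\sigma^{-1}=\alpha_j\qquad\text{and}\qquad\tau\alpha_j\tau^{-1}=\alpha_j\beta_j\qquad(j=1,\dots,m).$$
Suppose that each of $\alpha_j,\beta_j,\sigma,\tau$ moves a point $o\in Z$ by at most $1$. Then there is $p\in Z$ with $d(p,o)\le R(m,\e)$ and $\En_\alpha(p)\le\e$.
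\end{lemma}

\begin{proof}
We construct points $p_n$ with $\En_\alpha(p_n)\le(7/8)^n$ and $d(p_n,o)\le R_n$, where $R_n$ depends only on $m$ and $n$. Start with $p_0=o$ and $R_0=0$. Given $p_n$, put $z=\tau p_n$. Then $\En_\delta(z)=\En_\alpha(p_n)$ and $d(z,o)\le R_n+1$. So Proposition~\ref{prop:key} applies with $A=2(R_n+2)^2$ and $\eta=\frac14(7/8)^n$. It gives a point $p$ with $d(p,z)\le L(m,A,\eta)$ and
$$\En_\alpha(p)+\En_\alpha(\sigma p)=\En_\alpha(p)+\En_\beta(p)\le\frac74\Big(\frac78\Big)^n .$$
One of $p$ and $\sigma p$ can serve as $p_{n+1}$, with $R_{n+1}=R_n+L(m,A,\eta)+2$.
\end{proof}

\subsection{Lamplighter groups}
Fix $\ell\ge2$. Put $N=2^\ell$ and $\Omega=(\Z/N\Z)^3$. Let $\mathsf D$ be the dihedral group generated by the reflections $t\mapsto-t$ and $t\mapsto1-t$ of $\Z/N\Z$, and define
$$\Gamma=\F_2^{\,\Omega}\rtimes\mathsf D^3 .$$
This group is generated by seven involutions $s_1,\dots,s_7$, namely the six reflections and the indicator function of $0\in\Omega$.

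\begin{lemma}\label{lem:lamp}
Let $\Gamma$ act by isometries on a Hadamard space. If $d(p,s_jp)\le\theta$ for all $j$, then
$$\Big(\frac1{|\Gamma|}\sum_{g\in\Gamma}d(p,gp)^2\Big)^{1/2}\le45N^{3/2}\theta .$$
\end{lemma}

\begin{proof}
For $J\subseteq\Omega$ let $\Psi(J)$ be the root mean square of $d(p,gp)$ over $g\in\F_2^{\,J}$. If $g,h$ are commuting involutions, then~\eqref{eq:quad} for the points $p,gp,ghp,hp$ gives $d(p,ghp)^2\le d(p,gp)^2+d(p,hp)^2$. So, as in Enflo's argument~\cite{Enf},
$$\Psi(J\sqcup J')^2\le\Psi(J)^2+\Psi(J')^2 .$$
For $h\in\mathsf D^3$, conjugation by $h$ shows that $\Psi(hJ)\le\Psi(J)+2d(p,hp)$.

Put $\Psi_i=\Psi(\{0,\dots,2^i-1\}^3)$. For $i<\ell$, the cube of side $2^{i+1}$ is the disjoint union of eight translates of the cube of side $2^i$, and the translations have word length at most $6\cdot2^i$. Hence $\Psi_{i+1}\le\sqrt8\,(\Psi_i+12\cdot2^i\theta)$. Since $\Psi_0\le\theta$,
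$$\Psi(\Omega)=\Psi_\ell\le8^{\ell/2}\theta\Big(1+12\sum_{i=0}^\infty2^{-i/2}\Big)\le42N^{3/2}\theta .$$
Every element of $\mathsf D^3$ has word length at most $3N$, and the lemma follows.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:base}}
Let $V=\Gamma\times\Gamma$. For $k\in\Gamma$ consider the following permutations of $V$:
$$\alpha[k](g,h)=(kg,h),\quad\beta[k](g,h)=(g,kh),\quad\sigma(g,h)=(h,g),\quad\tau(g,h)=(g,gh).$$
Put $\alpha_j=\alpha[s_j]$ and $\beta_j=\beta[s_j]$. These two families commute, and the relations of Lemma~\ref{lem:afp} hold. Let $B_\ell$ be the graph on $V$ in which each vertex is joined to its images under
$$\alpha_1,\dots,\alpha_7,\ \beta_1,\dots,\beta_7,\ \sigma,\ \tau,\ \tau^{-1}.$$
It is connected and $17$-regular, and $\log|V|\ge N^3$.

Let $X$ be flatly stratified and let $f:V\to X$ be nonconstant. Rescale $X$ so that the mean squared edge length of $f$ is $1/17$. Let $Z=X^V$ with the normalized $\ell_2$ metric. This space is flatly stratified, and a permutation $\pi$ of $V$ acts on it isometrically by composition with $\pi^{-1}$. Each of the seventeen permutations above moves the point $f\in Z$ by at most $1$.

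Fix $\e>0$ and write $R=R(7,\e)$. Lemma~\ref{lem:afp} gives $p\in Z$ with $d(p,f)\le R$ and $\En_\alpha(p)\le\e$. Thus $d(p,\alpha_jp)\le\sqrt{28\e}$ for all $j$. By Lemma~\ref{lem:lamp},
$$\Big(\frac1{|\Gamma|}\sum_{k\in\Gamma}d(f,\alpha[k]f)^2\Big)^{1/2}\le2R+45\sqrt{28\e}\,N^{3/2}.$$
Conjugating by $\sigma$ gives the same bound for $\beta$, with $2$ added to the right-hand side. The permutations $\alpha[k]\beta[k']$ act simply transitively on $V$. Therefore
\begin{align*}
\frac1{|V|^2}\sum_{x,x'\in V}d_X(f(x),f(x'))^2&=\frac1{|\Gamma|^2}\sum_{k,k'\in\Gamma}d\big(f,\alpha[k]\beta[k']f\big)^2\\
&\le\Big(4R+2+90\sqrt{28\e}\,N^{3/2}\Big)^2 .
\end{align*}
The number $R$ does not depend on $X$, $f$ or $\ell$. So
$$\limsup_{\ell\to\infty}\frac{\gamma_*(B_\ell)}{\log|V(B_\ell)|}\le17\cdot90^2\cdot28\,\e .$$
Since $\e$ is arbitrary, this proves Lemma~\ref{lem:base}, and with it Theorem~\ref{thm:strat}.\qed

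\section{Polyhedra, buildings and the rank metric}\label{sec:deduce}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\{G_n\}_{n=1}^\infty$ be given by Theorem~\ref{thm:strat}, and put $C=2\sup_n\gamma_*(G_n)$.

Let $X$ be of type (I) or (II). In the second case its cells are the apex and the cones over the spherical cells. Let $q$ lie in the relative interior of a $k$-dimensional cell. A small ball around $q$ is isometric to a ball around the origin in the product of $\R^k$ with the cone over the link of that cell, and the cell corresponds to the factor $\R^k$; see~\cite[Ch.~I.7]{BH}. So each open cell is a countable union of strata. If there are countably many cells, as in the locally finite case, then $X$ is flatly stratified.

If there are finitely many isometry types of cells, then every geodesic segment lies in a finite subcomplex and every subcomplex is closed~\cite[Ch.~I.7]{BH}. Given a finite subset of $X$, start with a finite subcomplex containing it. Repeatedly adjoin finite subcomplexes containing the geodesics between the points of a countable dense subset of the current complex. The union is a closed convex subcomplex with countably many cells, so it is a flatly stratified Hadamard space. Since~\eqref{eq:poincare} involves finitely many points, $\gamma(G_n,d_X^2)\le C/2$ for types (I) and (II).

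For type (III) we use Wang's reduction to tangent cones~\cite{Wan}. Given $f:V(G_n)\to X$, let $b$ be its barycenter and let $g=\log_b\circ f$. The first variation formula gives $\sum_u\ip{g(u)}{g(v)}\le0$ for every $v$. Hence
$$\sum_{u,v}d_X(f(u),f(v))^2\le2\sum_{u,v}\big(|g(u)|^2+|g(v)|^2\big)\le2\sum_{u,v}|g(u)-g(v)|^2 .$$
Now apply the bound for type (II) to $g$, and recall that $\log_b$ is $1$-Lipschitz.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rank}]
We may assume that the subspaces have dimension $l$ in $\F^N$, with $0<l<N$. Let $X$ be the Euclidean cone over the spherical building of $\F^N$. It is a Hadamard space of type (II). A basis of $\F^N$ determines an apartment, whose cone is an isometrically embedded copy of the hyperplane $\mathbf 1^\perp\subseteq\R^N$. The subspace spanned by the basis vectors indexed by $I$ corresponds to the ray through $\mathbf 1_I-\frac{|I|}N\mathbf 1$.

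Map each $l$-dimensional subspace $W$ to the point $x_W$ of its ray at distance $\sqrt{l(N-l)/N}$ from the apex. Any two subspaces are spanned by subsets of a common basis, so
$$d_X(x_W,x_{W'})^2=2\dim\big(W/(W\cap W')\big).$$
The assertion about subspaces now follows from Theorem~\ref{thm:main}. If $W,W'\subseteq\F^l\oplus\F^k$ are the graphs of matrices $M,M'$, then $\dim(W/(W\cap W'))=\rank(M-M')$.
\end{proof}

\begin{remark}\label{rem:SL3}
A classical expander need not satisfy Corollary~\ref{cor:rank}. Let $\mathscr R=\F_2[t]/(t^{2n})$, and consider the Cayley graph of $SL_3(\mathscr R)$ with respect to the elementary matrices whose off-diagonal entry is $1$ or $t$. These graphs are classical expanders because $SL_3(\F_2[t])$ has property $(T)$. Let $W\subseteq\mathscr R^3$ be the $3n$-dimensional space of vectors whose entries have degree less than $n$, and assign the subspace $gW$ to the vertex $g$. Every generator $s$ satisfies $\dim(W/(W\cap sW))\le1$. For a nonzero $x\in W$ and a uniformly random $g$, the vector $gx$ is uniform among the vectors with the same $t$-adic valuation as $x$, so it lies in $W$ with probability $2^{-3n}$. Thus the mean of $|W\cap gW|$ is at most $2$, and the mean of $\dim(W/(W\cap gW))$ is at least $3n-1$.
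\end{remark}

\begin{remark}\label{rem:general}
Sections~\ref{sec:iter} and~\ref{sec:base} use the stratification only through Proposition~\ref{prop:key}. A proof of that proposition for all Hadamard spaces, with any constant smaller than $2$ in place of $3/2$, would therefore give expanders with respect to all Hadamard spaces. We do not know whether it holds in this generality.
\end{remark}

\end{document}
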